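\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sA}{\mathbf A}
\newcommand{\sB}{\mathbf B}
\newcommand{\pos}{\mathfrak p}
\newcommand{\start}{\mathfrak s}
\newcommand{\dom}{\operatorname{Dom}}
\newcommand{\ar}{\operatorname{ar}}
\newcommand{\adr}{\operatorname{adr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\closed}{\mathsf{closed}}
\newcommand{\open}{\mathsf{open}}

\title{Almost Tight Lower Bounds for Existential Pebble Games\\ and $k$-Consistency Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The winner of the existential $k$-pebble game on two structures of total size $N$, and hence the outcome of the strong $k$-consistency test, can be computed in time $O(N^{2k})$. Berkholz proved for $k\ge 15$ that multi-tape Turing machines cannot do this in time $O(N^{(k-2)/12-\varepsilon})$. We raise the lower bound to $N^{2k-2}$, up to a polylogarithmic factor. The bound is unconditional, holds for every $k\ge2$, and also applies to random access machines.

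The exponent is optimal for $k=2$, which is arc consistency. It is optimal for every $k$ if Spoiler has to place each new pebble next to an old one. For the unrestricted game with $k\ge3$ a factor of about $N^2$ remains, and we show that a lower bound with any larger exponent would imply a polynomially superlinear time lower bound for quantified Boolean formulas.
\end{abstract}

\section{Introduction}

An instance of the constraint satisfaction problem (CSP) can be written as a pair of finite relational structures. The elements of $\sA$ are the variables, the elements of $\sB$ are the values, and the solutions are the homomorphisms from $\sA$ to $\sB$ \cite{FV98}. The standard polynomial-time relaxation of this NP-complete problem is the strong $k$-consistency test. It repeatedly discards assignments to fewer than $k$ variables that cannot be extended to some further variable. If the empty assignment survives, one says that strong $k$-consistency can be established. The cases $k=2$ and $k=3$ are known as arc consistency and path consistency.

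Kolaitis and Vardi \cite{KV95,KV00} gave two other descriptions of the test. It succeeds exactly if every existential-positive sentence with $k$ variables that holds in $\sA$ also holds in $\sB$, and exactly if Duplicator wins the existential $k$-pebble game on $\sA$ and $\sB$. Let $\|\sA\|$ be the number of elements and tuples of $\sA$, and let $N=\|\sA\|+\|\sB\|$. A random access machine (RAM) can decide these equivalent conditions in time $O(N^{2k})$ \cite{Coo89,KV00}. Berkholz \cite{Ber13} showed that for $k\ge15$ no multi-tape Turing machine decides them in time $O(N^{(k-2)/12-\varepsilon})$. We multiply this exponent by more than $24$ and bring it within an additive $2$ of the upper bound.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is a constant $c$ with the following property. Let $\mathbb A$ be a deterministic multi-tape Turing machine or RAM that determines the winner of the existential $k$-pebble game on pairs of directed acyclic graphs. Then for every sufficiently large $N$ there is a pair with $\|\sA\|+\|\sB\|\le N$ on which $\mathbb A$ takes at least
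\[
N^{2k-2}/(\log N)^c
\]
steps. In particular, for no $\varepsilon>0$ can the game or the strong $k$-consistency test be decided in deterministic time $O(N^{2k-2-\varepsilon})$.
\end{theorem}

Berkholz and Verbitsky \cite{BV13} observed that arc consistency on binary structures can be tested in time $O(N^2)$ and asked whether a subquadratic algorithm exists. By Theorem~\ref{thm:main}, at most a polylogarithmic factor can be saved.

For $k\ge3$ we do not determine the exact exponent, but the next theorem explains why our bound stops at $2k-2$. Call a move of Spoiler \emph{local} if he pebbles a neighbor of a vertex that still carries a pebble, or if the board is empty. In the \emph{local game} only such moves are allowed.

\begin{theorem}\label{thm:tight}
Let $k\ge2$, and consider the existential $k$-pebble game on directed graphs.
\begin{enumerate}
\item[(i)] Theorem~\ref{thm:main} also holds for the local game, and a RAM can determine the winner of the local game in time $O(N^{2k-2})$.
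\item[(ii)] Let $\delta\ge0$. If quantified Boolean formulas of length $n$ can be evaluated in time $O(n^{1+\delta})$ on multi-tape Turing machines or on RAMs, then the winner of the unrestricted game can be determined in time $N^{(2k-2)(1+\delta)}(\log N)^{O(1)}$ in the same model.
\end{enumerate}
\end{theorem}

Thus the exponent of the local game on RAMs is exactly $2k-2$ for every $k$. A lower bound with a larger exponent for the unrestricted game, even for one value of $k$, would rule out time $O(n^{1+\delta})$ for quantified Boolean formulas for some $\delta>0$. To our knowledge this is open in both models.

The proof of Theorem~\ref{thm:main} passes through a game on a product of $m$ automata with $n$ states each. We show that this game can simulate a RAM for almost $n^m$ steps, so that diagonalization gives a lower bound of almost $n^m$. We then reduce the game on $2k-2$ automata to the existential $k$-pebble game with only a constant-factor increase in size. Each of $k-1$ pebble pairs stores two states, one in each structure.

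\subsection{Related Work}

Kolaitis and Panttaja \cite{KP03} proved that the existential $k$-pebble game is complete for PTIME for each fixed $k\ge2$, and for EXPTIME if $k$ belongs to the input. The bound of \cite{Ber13} comes from a cubic reduction from a pebble game for which Adachi, Iwata and Kasai \cite{AIK84} had obtained an exponent of about $k/4$. We know of no later improvement that applies to all algorithms. For algorithms that work by constraint propagation, a quadratic lower bound for $k=2$ was proved in \cite{BV13}. Berkholz \cite{Ber14} then showed for all $k$ that such algorithms need $\Omega(|A|^{k-1}|B|^{k-1})$ nested steps, where $A$ and $B$ are the universes. Theorem~\ref{thm:main} obtains the same exponent for arbitrary algorithms, and with the input size in place of the number of elements.

Our reduction takes several ideas from these papers. A one-way switch that Spoiler can pass only by using all his pebbles appears in \cite{KP03} and is developed in \cite{Ber13}. From \cite{Ber13} we also take the blank answers, Duplicator's choice between restarting and moving on at a critical position, and the use of two switches to start the game. Information is stored in both structures in \cite{Ber14}. The earlier switches have quadratically many edges. Ours has linearly many, and it also does the work of the rule, choice and initialization gadgets of \cite{Ber13}.

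The product game is the intersection non-emptiness problem for deterministic top-down tree automata. Distributing a work tape over several automata is a standard technique, see \cite{KLV03}. Swernofsky and Wehar \cite{SW15} obtained unconditional bounds of the form $n^{\Omega(m)}$ for intersection problems involving pushdown or tree automata. To get the exponent $m$ we need a sharp form of the simulation of time by alternating space \cite{CKS81}, in which $T$ steps of a RAM cost only $\log T+O(\log\log T)$ bits. Heath, Kolesnikov and Ostrovsky \cite{HKO23} and Heath \cite{Hea23} showed that circuits with cycles simulate RAMs with polylogarithmic overhead. We follow the plan of \cite{Hea23}, which reduces memory access to pointers that are followed only once, and follows them through a permutation network that is routed online. We give a complete construction because we need every wire to be described by overwriting bits of a gate's name.

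Two recent preprints prove unconditional bounds for neighboring problems: a quadratic bound for pushdown reachability on multi-tape Turing machines \cite{BM26}, and an $n^{\Omega(k)}$ bound for $k$-dimensional Weisfeiler--Leman equivalence \cite{OAI26}. We do not use their results.

\subsection{Further Applications}

In the theory of CSPs the structure $\sB$ is often fixed. The test then runs in time $O(\|\sA\|^k)$, and our lower bound is within an additive $1$ of this exponent.

\begin{corollary}\label{cor:fixed}
For every $k\ge3$ there is a directed acyclic graph $\sB_k$ such that for no $\varepsilon>0$ the existential $k$-pebble game on a given $\sA$ and $\sB_k$ can be decided in deterministic time $O(\|\sA\|^{k-1-\varepsilon})$. The corresponding statement with Spoiler's graph fixed holds as well.
\end{corollary}

Like the bound of \cite{Ber13}, ours extends to existential sentences in which atoms may be negated.

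\begin{corollary}\label{cor:neg}
Theorem~\ref{thm:main} also holds for the problem of deciding whether every existential $k$-variable sentence that holds in $\sA$ holds in $\sB$.
\end{corollary}

\section{Two Games and the Proof of Theorem \ref{thm:main}}

We write $[n]=\{1,\dots,n\}$. Graphs are given by lists of vertices and edges.

A RAM has finitely many registers and a memory indexed by the natural numbers. It can load, store, branch and apply operations to its registers, each at unit cost. We fix an arbitrary finite set of operations that includes the usual arithmetic and in which every operation is computable in time polynomial in the length of its operands. Constants may depend on this set. We require that during the first $t$ steps on an input of size $N$ all numbers have $O(\log(N+t))$ bits. Such machines simulate word RAMs and multi-tape Turing machines with constant overhead.

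A position of the \emph{existential $k$-pebble game} on $\sA$ and $\sB$ is a partial map from $A$ to $B$ consisting of at most $k$ pairs, the pebbled pairs. The game starts from the empty map. In each round Spoiler removes some pairs so that at most $k-1$ remain, and then pebbles a further element of $A$. Duplicator chooses its image. Spoiler wins as soon as the position is not a partial homomorphism, and Duplicator wins if this never happens. We say that Spoiler \emph{can reach} a set of positions if he can force the play to enter that set or to end with his win.

\begin{definition}[\cite{KV95}]
A \emph{winning strategy} for Duplicator is a nonempty family $\mathcal H$ of partial homomorphisms that is closed under restrictions and has the \emph{extension property}: for all $g\in\mathcal H$ with $|\dom(g)|<k$ and all $v\in A$, some member of $\mathcal H$ extends $g$ and is defined on $v$.
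\end{definition}

Now let $\Sigma$ be a finite alphabet in which each letter $\sigma$ has an arity $\ar(\sigma)\ge0$. An \emph{automaton} over $\Sigma$ has a finite set of states, one of which is initial. At each state $p$ certain letters are \emph{enabled}, and for each enabled $\sigma$ and each $j\in[\ar(\sigma)]$ there is a successor state $p^{\sigma,j}$.

\begin{definition}
A position $\pos$ of the \emph{product game} on $m$ automata consists of one state of each. The start position $\start$ consists of the initial states. A letter is enabled at $\pos$ if it is enabled at all $m$ states. In each round Player~1 chooses an enabled letter $\sigma$. If $\ar(\sigma)=0$, he wins. Otherwise Player~2 chooses $j\in[\ar(\sigma)]$, and the game continues from the tuple $\pos^{\sigma,j}$ of successors. Player~2 wins if Player~1 cannot move or the play is infinite.
\end{definition}

For fixed $m$ and $\Sigma$, and at most $n$ states per automaton, the winner can be found in time $O(n^m)$ by searching the game graph. In Section~\ref{sec:product} we show that this is essentially optimal.

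\begin{theorem}\label{thm:product}
There is an alphabet $\Sigma_0$ with five letters such that for every $m\ge2$ there is a constant $c$ with the following property. Every RAM that decides the product game on $m$ automata over $\Sigma_0$ takes, for every sufficiently large $n$, at least $n^m/(\log n)^c$ steps on some instance with at most $n$ states per automaton.
\end{theorem}

The second ingredient is proved in Section~\ref{sec:reduction}.

\begin{lemma}[Main Lemma]\label{lem:main}
Fix $\ell\ge1$ and $\Sigma$. From automata $\mathcal A_1,\dots,\mathcal A_\ell,\mathcal B_1,\dots,\mathcal B_\ell$ over $\Sigma$, a RAM can compute in linear time two directed acyclic graphs $G_S$ and $G_D$ with these properties.
\begin{itemize}
\item If Player~1 wins the product game on the $2\ell$ automata, then Spoiler wins the existential $(\ell+1)$-pebble game on $G_S$ and $G_D$, and he needs only local moves.
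\item If Player~2 wins the product game, then Duplicator wins the unrestricted existential $(\ell+1)$-pebble game on $G_S$ and $G_D$.
\item $G_S$ depends only on the $\mathcal A_i$, and $\|G_S\|$ is linear in their total number of states. The same holds for $G_D$ and the $\mathcal B_i$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell=k-1$ and $m=2k-2$. On automata over $\Sigma_0$ with at most $n$ states each, Lemma~\ref{lem:main} produces graphs of total size at most $Cn$ for a constant $C$. Let $f(N)$ be the largest number of steps that $\mathbb A$ takes on a pair of size at most $N$. The reduction followed by $\mathbb A$ decides the product game on a RAM in time $O(n\log n+f(Cn))$, where the first term allows for writing the graphs in binary. Theorem~\ref{thm:product} with $n=\lfloor N/C\rfloor$ gives $f(N)=\Omega(N^{2k-2}/(\log N)^c)$. Increasing $c$ by one absorbs the constant factor.
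\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
Argue in the same way with $m=\ell=k-1$. Let each $\mathcal B_i$ have a single state at which all letters are enabled. These automata do not affect the product game, and $G_D$ is a fixed graph. To fix $G_S$, make the $\mathcal A_i$ trivial instead.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:neg}]
This logic corresponds to the game in which Duplicator must maintain a partial isomorphism. Fix a finite simple graph $H$ such that for any two disjoint sets with fewer than $k$ vertices in total, some other vertex is adjacent to all of the first set and none of the second. A large random graph has this property. Let $G_D\times H$ have an edge from $(v,u)$ to $(v',u')$ if $(v,v')\in E(G_D)$ and $\{u,u'\}\in E(H)$. This graph is acyclic and has size $O(\|G_D\|)$.

A winning family of partial isomorphisms from $G_S$ to $G_D\times H$ projects to a winning strategy on $G_S$ and $G_D$. Conversely, Duplicator can follow a winning strategy in the first component, while in the second she embeds the pebbled vertices, with directions ignored, as an induced subgraph of $H$. The resulting map is injective and preserves edges and non-adjacency. As both graphs are acyclic, it is a partial isomorphism. So we can use $G_D\times H$ in the proof of Theorem~\ref{thm:main}.
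\end{proof}

\section{The Reduction}\label{sec:reduction}

Let $P_i$ and $Q_i$ be the state sets of $\mathcal A_i$ and $\mathcal B_i$. We write positions of the product game as $(p_1,\dots,p_\ell,q_1,\dots,q_\ell)$. We add a letter $\iota$ of arity one that is enabled only at the initial states and leads from each of them to itself. This does not change the winner.

We first construct two vertex-colored undirected graphs. The vertices of $G_S$ are called \emph{variables}. The color of a variable is its name without the index $p\in P_i$, if it has one. For each color we list a set of \emph{values}, and these are the vertices of that color in $G_D$. Values of different colors are different vertices. The edges are specified by \emph{constraints}. A constraint names pairs of variables, which become edges of $G_S$, and a condition. The pairs of values that satisfy the condition become edges of $G_D$. This is well defined because no condition depends on $p$ and each pair of colors occurs in at most one constraint.

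The \emph{boundary variables} are a variable $z$ with values $0$ and $1$, called \emph{phases}, and the variables
\[
x^\phi_{i,p}\quad(\phi\in\{0,1\},\ i\in[\ell],\ p\in P_i)\qquad\text{with values in } Q_i\cup\{\bot\}.
\]
A position $\pos$ of the product game is represented by the $\ell$ pebble pairs $x^\phi_{i,p_i}\mapsto q_i$. We call this \emph{$\pos$ on $x^\phi$}. Spoiler is free to pebble $x^\phi_{i,p}$ for a wrong state $p$, but then Duplicator will give the blank answer $\bot$.

\subsection{The Switch}

There is one \emph{switch} $M(\phi,\sigma)$ for each phase $\phi$ and each $\sigma\in\Sigma\cup\{\iota\}$. Let $P_i^\sigma$ and $Q_i^\sigma$ be the sets of states at which $\sigma$ is enabled, and let $J=[\ar(\sigma)]$. The switch has the following \emph{inner variables}, for $i,h\in[\ell]$, $p\in P_i^\sigma$ and $j\in J$. They and their colors belong to this switch alone.
\begin{center}
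\begin{tabular}{ll}
variable & values\\ \hline
$a_{i,p}$ & $(Q_i^\sigma\times[\ell])\cup\{\bot\}$\\
$b_{i,p}$ & $\closed(h')$ for $h'\in[\ell]$, and $\open(j',q)$ for $j'\in J$, $q\in Q_i^\sigma\cup\{\bot\}$\\
$y_{i,p,j}$ & $Q_i\cup\{\bot\}$\\
$o_h$ & $\{0,\dots,\ell\}$\\
$d$ & $\{0\}\cup J$
\end{tabular}
\end{center}
Think of pigeons $0,\dots,\ell$ and holes $1,\dots,\ell$. The value $(q,h)$ of $a_{i,p}$ carries the state $q$ and claims hole $h$ for pigeon $i$. The value $\closed(h)$ claims hole $h$ for pigeon $0$. If the pigeons $1,\dots,\ell$ take all holes, the switch has to open, and Duplicator selects the direction $j$. The variable $o_h$ records the owner of hole $h$, and $d$ records the direction. Variables with different indices $i$ are compared only through these few variables, which keeps both graphs sparse. The constraints are as follows.
\begin{enumerate}
\item[(E1)] For $\sigma\ne\iota$, between $x^\phi_{i,p}$ and $a_{i,p}$: if $x^\phi_{i,p}=q\in Q_i^\sigma$, then $a_{i,p}\in\{q\}\times[\ell]$; if $x^\phi_{i,p}\in Q_i\setminus Q_i^\sigma$, then $a_{i,p}=\bot$.

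For $\sigma=\iota$, between $z$ and $a_{i,p}$: if $z=\phi$, then $a_{i,p}\neq\bot$.
\item[(E2)] Between $a_{i,p}$ and $o_h$: if $a_{i,p}=(q,h)$ for some $q$, then $o_h=i$.
\item[(E3)] Between $b_{i,p}$ and $o_h$: if $b_{i,p}=\closed(h)$, then $o_h=0$.
\item[(E4)] Between $a_{i,p}$ and $b_{i,p}$: if $a_{i,p}=(q,h)$, then $b_{i,p}=\closed(h')$ for some $h'\ne h$ or $b_{i,p}=\open(j,q)$ for some $j$.
\item[(E5)] Between $b_{i,p}$ and $d$: if $b_{i,p}$ is closed, then $d=0$; if $b_{i,p}=\open(j,q)$, then $d=j$.
\item[(E6)] Between $b_{i,p}$ and $y_{i,p,j}$: if $b_{i,p}=\open(j,q)$ with $q\neq\bot$, then $y_{i,p,j}=q^{\sigma,j}$; otherwise $y_{i,p,j}=\bot$.
\item[(E7)] Between $y_{i,p,j}$ and $x^{1-\phi}_{i,p'}$, where $p'=p^{\sigma,j}$: either $y_{i,p,j}=\bot$ or the two values are equal.
\end{enumerate}
Note that (E1) imposes nothing if $z\ne\phi$ and all variables $x^\phi_{i,p}$ are blank.

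The number of colors is constant. For each pair of colors, $G_S$ has at most one edge per state $p$, so it has linear size. In (E2), (E3), (E5) and the second form of (E1), one of the two variables has a bounded number of values. In the other constraints, each value of the first variable except $\bot$ is compatible with a bounded number of values of the second. So $G_D$ has linear size too, and both graphs can be listed in linear time. By construction, $G_S$ depends only on the $\mathcal A_i$ and $G_D$ only on the $\mathcal B_i$.

\subsection{Spoiler's Strategy}

With $\ell$ pebbles on the board, Spoiler can \emph{slide} one of them along an edge: he puts the spare pebble on the other end and then lifts the old one. If $\ell\ge2$, he can also punish a \emph{conflict}, that is, two pebbled variables whose values force different values on a common neighbor. He keeps these two pebbles and puts a third on the neighbor. These moves, and all others in this subsection, are local.

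\begin{lemma}\label{lem:through}
Let $\sigma$ be enabled at $\pos$. Suppose that for all $i\in[\ell]$ the variable $a_{i,p_i}$ of $M(\phi,\sigma)$ is pebbled with a value $(q_i,h_i)$. Then Spoiler can reach one of the positions $\pos^{\sigma,j}$ on $x^{1-\phi}$ with $j\in J$. In particular, he wins if $\ar(\sigma)=0$.
\end{lemma}

\begin{proof}
If $h_i=h_{i'}$ for some $i\ne i'$, then $\ell\ge2$ and (E2) gives a conflict. So we may assume that $h_1,\dots,h_\ell$ are all the holes. Spoiler puts the spare pebble on $b_{1,p_1}$. The answer $\closed(h_1)$ violates (E4). An answer $\closed(h_i)$ with $i\ge2$ is in conflict with $a_{i,p_i}$ by (E2) and (E3). Hence, by (E4), Duplicator has to answer $\open(j,q_1)$ for some $j\in J$.

For $i=2,\dots,\ell$ in turn, Spoiler moves the pebble from $a_{i-1,p_{i-1}}$ to $b_{i,p_i}$. To avoid a conflict with $b_{1,p_1}$ at $d$, the answer must be open with the same $j$. By (E4) it is $\open(j,q_i)$. Finally he lifts the pebble from $a_{\ell,p_\ell}$ and slides each remaining pebble from $b_{i,p_i}$ to $y_{i,p_i,j}$, and from there along the edge (E7). In both steps Duplicator must answer $q_i^{\sigma,j}$.
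\end{proof}

\begin{lemma}\label{lem:spoiler}
If Player~1 wins the product game, then Spoiler wins on the colored graphs with $\ell+1$ pebbles and local moves.
\end{lemma}

\begin{proof}
Spoiler pebbles $z$ and receives an answer $\phi$. He then pebbles the $\ell$ variables $a_{i,p}$ of $M(\phi,\iota)$ and lifts the pebble from $z$. By (E1) and Lemma~\ref{lem:through} he can reach $\start$ on $x^{1-\phi}$.

Whenever he has reached a position $\pos$ on some $x^{\phi'}$, he takes the letter $\sigma\in\Sigma$ prescribed by the winning strategy of Player~1 and slides his pebbles to the variables $a_{i,p_i}$ of $M(\phi',\sigma)$. By (E1), Lemma~\ref{lem:through} applies again, and he treats the resulting $j$ as the move of Player~2. After finitely many rounds Player~1 chooses a letter of arity zero, and Spoiler wins.
\end{proof}

\subsection{Duplicator's Strategy}

Assume that Player~2 wins, and let $\mathcal K$ be the set of positions from which she wins. Then $\start\in\mathcal K$. For every $\pos\in\mathcal K$ and every $\sigma$ enabled at $\pos$ there is a $j\in[\ar(\sigma)]$ with $\pos^{\sigma,j}\in\mathcal K$.

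For a phase $\phi$ and $\pos\in\mathcal K$, the \emph{boundary function} $\beta^\phi_\pos$ maps $z$ to $\phi$, extends $\pos$ on $x^\phi$, and maps all other boundary variables to $\bot$. Fix such a function and a switch $M=M(\phi',\sigma)$. The \emph{input} of $M$ is $\pos$ if $\sigma\ne\iota$, and $\start$ if $\sigma=\iota$. From now on $(p_1,\dots,p_\ell,q_1,\dots,q_\ell)$ denotes this input.

Pigeon $i\in[\ell]$ is \emph{present} if $\phi'=\phi$, $p_i\in P_i^\sigma$ and $q_i\in Q_i^\sigma$. The switch is \emph{active} if the pigeons $1,\dots,\ell$ are all present. Let $V_i=\{a_{i,p_i}\}$ if $i$ is present and $V_i=\emptyset$ otherwise. Let $V_0$ be the set of all $b$-variables of $M$.

An injection $\mu\colon[\ell]\to\{0,\dots,\ell\}$ assigns an owner to each hole and misses exactly one pigeon $t$. We define $f_\mu$ on all inner variables of $M$ outside $V_t$ by
\begin{align*}
f_\mu(o_h)&=\mu(h), & f_\mu(a_{i,p_i})&=(q_i,\mu^{-1}(i))\quad\text{for present } i\ne t,\\
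f_\mu(d)&=0, & f_\mu(b_{i,p})&=\closed(\mu^{-1}(0))\quad\text{for all $i,p$, if } t\ne0,
\end{align*}
and by $\bot$ on the remaining $a$-variables and on all $y$-variables.

The map $\beta^\phi_\pos\cup f_\mu$ is a partial homomorphism. Indeed, (E1) holds by the definition of presence, (E2)--(E4) hold because each pigeon claims only the hole it owns, and (E5)--(E7) hold because no $b$-variable is open and all $y$-variables are blank. If $M$ is not active, we can choose $\mu$ so that it misses a pigeon in $[\ell]$ that is not present. Then $f_\mu$ is defined on all inner variables of $M$.

\begin{definition}
A partial homomorphism $f$ from $G_S$ to $G_D$ is \emph{good} if it extends some boundary function and, for every switch $M$, one of the following holds:
\begin{itemize}
\item $f$ is defined on all inner variables of $M$, or
\item $M$ is active and the restriction of $f$ to its inner variables is some $f_\mu$.
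\end{itemize}
\end{definition}

No edge joins inner variables of different switches. Hence, once the boundary function is fixed, the switches can be treated independently, and we have just seen that each has an admissible choice. In particular, good maps exist. Moreover, every partial homomorphism that consists of a boundary function and values for all inner variables of one switch extends to a good map.

\begin{lemma}\label{lem:duplicator}
The restrictions of good maps form a winning strategy for Duplicator in the existential $(\ell+1)$-pebble game on the colored graphs.
\end{lemma}

\begin{proof}
Only the extension property needs proof. Let $f$ be good with boundary function $\beta^\phi_\pos$, let $g\subseteq f$ with $|\dom(g)|\le\ell$, and let $v$ be a variable. We may assume $v\notin\dom(f)$. Then $v$ lies in an active switch $M=M(\phi,\sigma)$ on which $f$ equals some $f_\mu$, and $v\in V_t$ for the pigeon $t$ missed by $\mu$. Call a hole $h$ \emph{guarded} if $\dom(g)$ meets $\{o_h\}\cup V_{\mu(h)}$.

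\smallskip\noindent\textbf{Case 1: some hole $h$ is not guarded.}
Let $\mu'$ arise from $\mu$ by giving $h$ to pigeon $t$, and replace $f_\mu$ by $f_{\mu'}$. The new map is good and is defined on $v$. It agrees with $f$ on $\dom(f)\setminus(\{o_h\}\cup V_{\mu(h)})$, so it extends $g$.

\smallskip
In the remaining cases all holes are guarded. The $\ell$ sets $\{o_h\}\cup V_{\mu(h)}$ are pairwise disjoint, so $\dom(g)$ is contained in their union. Duplicator may therefore change the boundary function and her choices on all other switches. She moves to phase $1-\phi$, in which (E1) imposes nothing on $M$. It suffices to find a boundary function of this phase and compatible values for all inner variables of $M$ that agree with $g$.

\smallskip\noindent\textbf{Case 2: all holes are guarded and $t\ne0$.}
Take $\beta^{1-\phi}_\pos$ and extend $f_\mu$ by $a_{t,p_t}\mapsto\bot$. The new value satisfies (E2) and (E4). Constraint (E7) still holds because the $y$-variables of $M$ are blank.

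\smallskip\noindent\textbf{Case 3: all holes are guarded and $t=0$.}
Now $\dom(g)$ contains only $a$- and $o$-variables. The input of $M$ lies in $\mathcal K$, and $\sigma$ is enabled there because $M$ is active. Choose $j$ such that the corresponding successor $\pos'$ of the input lies in $\mathcal K$, and take $\beta^{1-\phi}_{\pos'}$. Keep $f_\mu$ on the $a$- and $o$-variables and set
\[
d\mapsto j,\qquad b_{i,p_i}\mapsto\open(j,q_i),\qquad y_{i,p_i,j}\mapsto q_i^{\sigma,j}\qquad(i\in[\ell]).
\]
Map the other $b$-variables to $\open(j,\bot)$ and the other $y$-variables to $\bot$. Then (E2) holds as before, and (E3) holds because no $b$-variable is closed. Constraint (E4) holds because $a_{i,p_i}$ carries $q_i$ and the other $a$-variables are blank. Constraints (E5) and (E6) are immediate, and (E7) holds by the choice of $\pos'$.
\end{proof}

\subsection{Removing the Colors and Proof of the Main Lemma}

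\begin{proof}[Proof of Lemma~\ref{lem:main}]
Lemmas~\ref{lem:spoiler} and~\ref{lem:duplicator} give the result for colored graphs. Add to each graph one vertex of a new color that is adjacent to all other vertices. Both lemmas remain true, since Duplicator can map the new vertex to the new vertex, and now no vertex is isolated.

Number the colors $1,\dots,C$ and give the vertices of color $i$ the \emph{level} $2i-1$. Every edge joins two different levels, and we direct it upwards. Add to both graphs a path $r_0\to r_1\to\dots\to r_{2C}$, where $r_i$ has level $i$. For every old vertex $v$ of level $i$, add the edges $r_{i-1}\to v\to r_{i+1}$. Then forget the colors. The graphs are acyclic and still have linear size. A winning strategy of Duplicator on the colored graphs extends by the identity on the path.

For Spoiler, note that the longest directed path ending in a vertex of level $i$ has $i$ edges, and the longest one starting there has $2C-i$ edges. If Duplicator ever answers on a wrong level, he wins by walking with two pebbles along a path that she cannot match. Suppose that she answers an old vertex $v$ of level $i$ with $r_i$. As $i$ is odd, the only neighbors of $r_i$ are $r_{i-1}$ and $r_{i+1}$. Spoiler pebbles an old neighbor of $v$, which has odd level, and she must either violate the edge or answer on a wrong level. So on old vertices she has to respect the colors, and Spoiler can use Lemma~\ref{lem:spoiler}. All additional moves are local.
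\end{proof}

\section{The Lower Bound for the Product Game}\label{sec:product}

We first translate a RAM computation into a small system of Horn rules over bit strings, and then distribute the bits over $m$ automata. The second step requires that no rule compares two bits or moves a bit to another coordinate.

\subsection{Cube Programs}

A \emph{cube program} of dimension $s$ has finitely many predicates $P$, and its \emph{facts} are the expressions $P(z)$ with $z\in\{0,1\}^s$. For a partial assignment $\gamma$ of constants to coordinates, let $z[\gamma]$ be the result of overwriting $z$ by $\gamma$. A \emph{rule} has the form
\[
P(z)\leftarrow P_1(z[\gamma_1]),\dots,P_r(z[\gamma_r])\qquad\text{for all $z$ that agree with $\gamma$,}
\]
where $0\le r\le2$. The partial assignment $\gamma$ is the \emph{guard} and may be empty. A fact is \emph{derivable} if it has a finite derivation tree. One fact is designated as the \emph{goal}.

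Let $\Sigma_0$ consist of two letters $\mathsf 0,\mathsf 1$ of arity one and letters $\mathsf f_0,\mathsf f_1,\mathsf f_2$ with $\ar(\mathsf f_r)=r$.

\begin{lemma}\label{lem:cube}
Fix $m$. A cube program of dimension $s$ with $L$ rules can be turned in time $2^{s/m}(L+s)^{O(1)}$ into $m$ automata over $\Sigma_0$ with $O(L^22^{s/m})$ states each, such that Player~1 wins the product game if and only if the goal is derivable.
\end{lemma}

\begin{proof}
Name the rules by binary words of length $\lceil\log L\rceil$, and split the coordinates into $m$ blocks of size at most $\lceil s/m\rceil$. A state of the $i$th automaton is a triple $(P,u,\omega)$ of a predicate, an assignment to block $i$, and a binary word of length at most $\lceil\log L\rceil$. The letters $\mathsf0$ and $\mathsf1$ append a bit to $\omega$ and are enabled while there is room. The letter $\mathsf f_r$ is enabled if $\omega$ names a rule with head $P$ and $r$ premises whose guard agrees with $u$ on block $i$. Its $j$th successor consists of $P_j$, the assignment $u$ overwritten by $\gamma_j$ on block $i$, and the empty word. The initial states represent the goal and have empty $\omega$.

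In every play all automata agree on $P$ and $\omega$, so a position with empty $\omega$ represents a fact. Player~1 names a rule that yields this fact, and Player~2 chooses one of its premises. Hence Player~1 can force a win exactly if the fact has a finite derivation tree.
\end{proof}

We use the following normal form for RAM computations. A \emph{memory machine} consists of an initial configuration $c_0\in\{0,1\}^W$ and a Boolean circuit $F\colon\{0,1\}^{W}\times\{0,1\}^w\to\{0,1\}^W$. Every configuration $c$ contains two fixed fields $\adr(c)$ and $\val(c)$ of $w$ bits each. The run is given by $c_{t+1}=F(c_t,y_t)$. Here $y_t=\val(c_{t'})$ for the last $t'<t$ with $\adr(c_{t'})=\adr(c_t)$, and $y_t=0^w$ if there is no such $t'$. In other words, each step reads one cell and then overwrites it.

\begin{lemma}\label{lem:sim}
Given a memory machine and $\tau\ge1$, one can construct in time polynomial in $\tau$ and the size of the machine a cube program of dimension $\tau+2$ whose goal is derivable if and only if the first bit of $c_{2^\tau-1}$ is $1$.
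\end{lemma}

The next three subsections prove this lemma. The difficulty is that a fact has room for only one time index. To read from memory, we must replace $t$ by $t'$ without ever holding both.

\subsection{Signals and Layouts}

Let $T=2^\tau$ and $I=\{0,\dots,T-1\}$. We identify $z\in\{0,1\}^{\tau+2}$ with the number $\sum_{i=0}^{\tau+1}z_i2^i$, and call $\tau+1$ the \emph{spare coordinate}. A \emph{layout} is an injection $\nu\colon I\to\{0,1\}^{\tau+2}$, for example the identity $\id$. A \emph{signal} is a function $f\colon I\to\{0,1\}$. Functions on $I$ whose values are numbers or words are treated as tuples of signals.

To \emph{store} $f$ in $\nu$ means to introduce two predicates $f^\nu_0$ and $f^\nu_1$. The fact $f^\nu_b(z)$ is \emph{correct} if $z=\nu(t)$ and $b=f(t)$ for some $t\in I$. We say that $f$ is \emph{available in $\nu$ at $t$} if $f^\nu_{f(t)}(\nu(t))$ is derivable. Each layout also has a predicate $\In^\nu$, which is correct on the image of $\nu$. It has the rules $\In^\nu(z)\leftarrow f^\nu_b(z)$ for both $b$ and all signals $f$ stored in $\nu$.

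Our signals and layouts depend on the run of the machine. The rules use only their names, so they can be written down without knowing the run. Every rule will be \emph{sound}, which means that it leads from correct facts to a correct fact. Thus all derivable facts are correct, even though the rules refer to each other cyclically. We use four kinds of rules, in which $b,b',b''$ range over $\{0,1\}$.

\paragraph{Time.} The bits of $t$ are stored in $\id$ by rules without premises. The rule that gives bit $i$ the value $b$ has the guard $z_i=b$, $z_\tau=z_{\tau+1}=0$. These signals are available at every $t$.

\paragraph{Gates.} If $f(t)=\theta(g(t),h(t))$ for a Boolean function $\theta$, we use
\[
f^\nu_{\theta(b,b')}(z)\leftarrow g^\nu_b(z),\ h^\nu_{b'}(z).
\]
This is sound because $\nu$ is injective. So within one layout we can apply any circuit, and its outputs are available at $t$ if its inputs are.

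\paragraph{Delay.} Suppose that for every $t$ with $\nu(t)\not\equiv0\pmod{2^j}$ there is a $t^-<t$ with $\nu(t^-)=\nu(t)-1$. The \emph{delay of $f$ modulo $2^j$ with default $b_0$} is the signal $g$ with $g(t)=f(t^-)$ for these $t$, and $g(t)=b_0$ for all others. We store it by the rules
\begin{align*}
g^\nu_{b_0}(z)&\leftarrow\In^\nu(z)&&\text{if } z_0=\dots=z_{j-1}=0,\\
g^\nu_b(z)&\leftarrow\In^\nu(z),\ f^\nu_b(z-1)&&\text{if } z_0=\dots=z_{i-1}=0\text{ and } z_i=1,\text{ for each } i<j.
\end{align*}
Under the second guard, $z-1$ arises from $z$ by overwriting the coordinates $0,\dots,i$ with constants. The rules are sound because $\nu$ is injective. The delay is available in $\nu$ at $t$ provided that some signal is, and that $f$ is available in $\nu$ at all earlier times.

\paragraph{Transport.} Layouts $\nu$ and $\nu'$ are \emph{adjacent} if there is a coordinate $i$ such that $\nu(t)$ and $\nu'(t)$ agree outside $i$ for all $t$. Suppose that the \emph{steering signal} $e(t)=\nu'(t)_i$ is stored in $\nu$. We move a signal $f$ forwards and backwards by
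\begin{align*}
f^{\nu'}_b(z)&\leftarrow e^\nu_{b'}(z[i\mapsto b'']),\ f^\nu_b(z[i\mapsto b''])\qquad\text{if } z_i=b',\\
f^\nu_b(z)&\leftarrow e^\nu_{b'}(z),\ f^{\nu'}_b(z[i\mapsto b']).
\end{align*}
In both rules, a correct first premise shows that the two points involved are $\nu(t)$ and $\nu'(t)$ for one $t$. By injectivity, a correct second premise then gives $b=f(t)$. So the rules are sound. If $e$ is available in $\nu$ at $t$, and $f$ is available at $t$ in one of the two layouts, then $f$ is available at $t$ in the other.

\subsection{Following a Pointer}

\begin{lemma}\label{lem:route}
Let $\pi\colon I\to\{0,\dots,2T-1\}$ be injective and let $R$ be a tuple of signals, both stored in $\id$. Extend $R$ by zeros to arguments $\ge T$. We can store $R\circ\pi$ in $\id$ by sound rules, polynomially many in $\tau$ and the length of $R$, such that the following holds for every $t$. If $\pi$ is available in $\id$ at all times up to $t$, and if $\pi(t)\ge T$ or $R$ is available in $\id$ at $\pi(t)$, then $R\circ\pi$ is available in $\id$ at $t$.
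\end{lemma}

\begin{proof}
We connect the layouts $\id$ and $\pi$ by a chain of adjacent layouts. For $0\le j\le\tau+1$ write $t'\sim_jt$ if $\lfloor\pi(t')/2^j\rfloor=\lfloor\pi(t)/2^j\rfloor$, and let
\[
\rho_j(t)=|\{t'<t: t'\sim_jt\}|,\qquad \nu_j(t)=2^j\lfloor\pi(t)/2^j\rfloor+\rho_j(t).
\]
Since $\pi$ is injective, $\rho_j(t)<2^j$. So $\nu_j$ is a layout with spare coordinate $0$. We have $\nu_{\tau+1}=\id$ and $\nu_0=\pi$.

Fix $j\le\tau$. For $0\le i\le j+1$ let $\eta_i(t)$ arise from $\nu_{j+1}(t)$ by writing the bit $\pi(t)_j$ into the spare coordinate and replacing the coordinates below $i$ by those of $\nu_j(t)$. As $\nu_{j+1}$ and $\nu_j$ agree above coordinate $j$, consecutive members of
\[
\nu_{j+1},\ \eta_0,\ \eta_1,\ \dots,\ \eta_{j+1},\ \nu_j
\]
agree outside one coordinate.

We claim that every $\eta_i$ is injective. For $i=j+1$ this holds because $\eta_{j+1}$ agrees with $\nu_j$ outside the spare coordinate. Let $i\le j$ and suppose that $\eta_i(t')=\eta_i(t)$ with $t'<t$. The coordinates above $j$, including the spare one, show that $t'\sim_jt$. The coordinates $i,\dots,j$ show that $\rho_{j+1}(t)-\rho_{j+1}(t')<2^i$. Since $\sim_j$ refines $\sim_{j+1}$,
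\[
0<\rho_j(t)-\rho_j(t')\le\rho_{j+1}(t)-\rho_{j+1}(t')<2^i.
\]
But the coordinates below $i$ show that $\rho_j(t)\equiv\rho_j(t')\pmod{2^i}$. This contradiction proves the claim.

Next we provide the steering signals, for $j=\tau,\dots,0$ in turn. Suppose that $\pi$ is stored in $\nu_{j+1}$. For $b\in\{0,1\}$ consider the counters
\[
C_b(t)=|\{t'<t: t'\sim_{j+1}t,\ \pi(t')_j=b\}|,\qquad
C_b^+(t)=|\{t'\le t: t'\sim_{j+1}t,\ \pi(t')_j=b\}|.
\]
The layout $\nu_{j+1}$ lists each class of $\sim_{j+1}$ consecutively and in increasing order, starting at a multiple of $2^{j+1}$. So in this layout $C_b$ is the delay of $C_b^+$ modulo $2^{j+1}$ with default $0$. A circuit computes $C_b^+$ from $C_b$ and $\pi$. Since $\rho_j(t)=C_{\pi(t)_j}(t)$, a further circuit computes the number $\nu_j(t)$. Every steering signal between $\nu_{j+1}$ and $\nu_j$ is a bit of $\pi(t)$ or of $\nu_j(t)$. We can therefore transport these two numbers forwards step by step, and at the end $\pi$ is stored in $\nu_j$.

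If $\pi$ is available in $\nu_{j+1}$ at all times up to $t$, then so are the counters, by induction on time. Hence the steering signals, and finally $\pi$ in $\nu_j$, are available at these times too. Under the hypothesis of the lemma, all steering signals in the chain from $\id$ to $\pi$ are thus available at $t$, and $\In^\pi(\pi(t))$ is derivable.

For each signal $f$ in $R$ we now store $g=f\circ\pi$ in the layout $\pi$ by the sound rules
\[
g^\pi_b(z)\leftarrow\In^\pi(z),\ f^{\id}_b(z)\qquad\text{and}\qquad g^\pi_0(z)\leftarrow\In^\pi(z)\quad\text{if } z_\tau=1.
\]
By the hypothesis on $R$, one of them makes $g$ available in $\pi$ at $t$. We transport $g$ backwards along the whole chain to $\id$. The chain has $O(\tau^2)$ layouts, which gives the bound on the number of rules.
\end{proof}

\subsection{Simulating the Memory}

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
Write $\alpha_t=\adr(c_t)$. For $0\le j\le w$ let $\lambda_j(t)$ be the last $t'<t$ such that $\alpha_{t'}$ and $\alpha_t$ agree in their first $j$ bits. For $1\le j\le w$ let $\kappa_j(t)$ be the last $t'<t$ such that they agree in their first $j-1$ bits and differ in the $j$th. If there is no such $t'$, the value is $\bot$, which we encode by an extra bit.

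We have $\lambda_0(0)=\bot$ and $\lambda_0(t)=t-1$ for $t>0$. For $j\ge1$ and $u=\lambda_{j-1}(t)$,
\begin{equation}\label{eq:trie}
(\lambda_j(t),\kappa_j(t))=
\begin{cases}
(\bot,\bot)&\text{if } u=\bot,\\
(u,\kappa_j(u))&\text{if $\alpha_u$ and $\alpha_t$ agree in bit $j$,}\\
(\kappa_j(u),u)&\text{otherwise.}
\end{cases}
\end{equation}
This holds because no address used strictly between $u$ and $t$ shares its first $j-1$ bits with $\alpha_t$.

Let $\pi_j(t)=\lambda_j(t)$ if $\lambda_j(t)\neq\bot$, and $\pi_j(t)=T+t$ otherwise. Each $\pi_j$ is injective. Indeed, if $\lambda_j(t_1)=\lambda_j(t_2)\ne\bot$ and $t_1<t_2$, then $t_1$ would be a later candidate for $\lambda_j(t_2)$. Define
\[
R(t)=(c_t,\kappa_1(t),\dots,\kappa_w(t)),\qquad D_j=R\circ\pi_j,\qquad c^+_t=c_{t+1}.
\]
We store all these functions in $\id$, with the following rules.
\begin{enumerate}
\item $c$ is the delay of $c^+$ modulo $T$ with default $c_0$.
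\item A circuit computes $\lambda_0(t)$ from $t$.
\item For $j=0,\dots,w$, a circuit computes $\pi_j(t)$ from $t$ and $\lambda_j(t)$, and Lemma~\ref{lem:route} provides $D_j$. If $j<w$, a circuit computes $\lambda_{j+1}(t)$ and $\kappa_{j+1}(t)$ from $c_t$, $\lambda_j(t)$ and $D_j(t)$ according to \eqref{eq:trie}.
\item The word $y_t$ is the value field of the configuration in $D_w(t)$, and $F$ computes $c^+_t$ from $c_t$ and $y_t$.
\end{enumerate}
These rules are sound and can be listed in polynomial time.

We show by induction on $t$ that all these functions are available in $\id$ at $t$. If this holds at all earlier times, they become available at $t$ in the order listed. In particular, when Lemma~\ref{lem:route} is used, $\pi_j$ is available at all times up to $t$, and either $\pi_j(t)\ge T$ or $\pi_j(t)<t$. In the second case $R$ is available at $\pi_j(t)$ by induction.

Let $f(t)$ be the first bit of $c_t$, and take $f^{\id}_1(T-1)$ as the goal. If $f(T-1)=1$, the goal is derivable by availability. Otherwise it is not correct and hence not derivable.
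\end{proof}

\subsection{Proof of Theorem \ref{thm:product}}

Let $e$ be the code of a RAM program, and let $\tau\ge2$ be at least the length of $e$. Consider the run of this program that starts with empty memory and with $e$ and $\tau$ in its first two registers. Call the run \emph{short} if it halts within $2^{\tau-2}$ steps and all its numbers have at most $\tau^2$ bits.

We simulate short runs by a memory machine with $w=\tau^2+1$. Its configuration contains the program counter and the registers. A store takes one step. A load takes two, the second of which restores the cell. All other instructions, and all steps after halting, access the unused cell $2^{\tau^2}$. The first bit of the configuration becomes $1$ when the program accepts and then stays $1$. The operations of the RAM are computable in polynomial time, so the circuit $F$ can be constructed in time $\tau^{O(1)}$, with an exponent independent of $e$.

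Lemmas~\ref{lem:sim} and~\ref{lem:cube} turn this machine into an instance $\Gamma(e,\tau)$ of the product game on $m$ automata. If the run is short, then Player~1 wins $\Gamma(e,\tau)$ if and only if the run accepts. There is a constant $C$, independent of $e$, such that for large $\tau$ both the construction time and the number of states of each automaton are at most $2^{\tau/m}\tau^{C}$. The construction needs only numbers of $O(\tau)$ bits.

Let $\mathbb A$ be a RAM that decides the product game. Let $\mathbb D$ be the program that, given $e$ and $\tau$, constructs $\Gamma(e,\tau)$, runs $\mathbb A$ on it, and accepts if and only if Player~2 wins. From now on let $e$ be the code of $\mathbb D$. The run of $\mathbb D$ on $(e,\tau)$ cannot be short, since it would then accept if and only if Player~1 wins.

For large $n$ choose the largest $\tau$ with $2^{\tau/m}\tau^{C}\le n$. Then $\tau=\Theta(\log n)$ and $2^\tau=\Omega(n^m/(\log n)^{mC})$, and the automata in $\Gamma(e,\tau)$ have at most $n$ states. Put $c=mC+1$. Suppose that $\mathbb A$ takes fewer than $n^m/(\log n)^c$ steps on $\Gamma(e,\tau)$. Then $\mathbb D$ takes $O(n+n^m/(\log n)^c)$ steps, which is $o(2^\tau)$ because $m\ge2$, and it uses numbers of $O(\tau)$ bits. For all sufficiently large $n$ this makes the run short, a contradiction. \qed

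\section{Upper Bounds and the Proof of Theorem \ref{thm:tight}}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
(i) On the graphs of Lemma~\ref{lem:main}, the local game and the unrestricted game have the same winner. So the proof of Theorem~\ref{thm:main} applies to the local game.

For the upper bound, first compute the two adjacency matrices in time $O(N^2)$. Afterwards a position can be checked in constant time. There are $O(N^{2k-2})$ positions with at most $k-1$ pairs. The empty position has $O(N^2)$ combinations of a move and an answer. In any other position, a local move chooses a pebbled pair $(u,v)$ and an edge at $u$. Duplicator loses at once unless she answers along an edge at $v$. A combination of position, move and such an answer is determined by one edge of each graph, at most $k-2$ further pairs, and a bounded amount of other information. So there are $O(N^{2k-2})$ of them, and each leads to a bounded number of positions when Spoiler lifts pebbles. The resulting reachability game can be built and solved in time linear in this number.

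(ii) There are at most $L=(N^2+1)^{k-1}$ positions with fewer than $k$ pairs. The set of those from which Spoiler wins within $i$ rounds grows strictly with $i$ until it becomes stable. So if he wins at all, he wins within $L$ rounds. This is expressed by
\[
\exists s_1\,\forall d_1\cdots\exists s_L\,\forall d_L\,\exists i\ \Psi.
\]
Here $s_j$ and $d_j$ encode the two moves of round $j$ and $i$ encodes a round, each by $O(\log N)$ bits. Strings that encode nothing legal stand for a default choice. The condition $\Psi$ says that the position after round $i$ is not a partial homomorphism.

A circuit of size $O(L\log N)$ computes all positions and selects the $i$th. Only this one position has to be compared with the edge lists, which takes $O(N\log N)$ further gates. Existentially quantified variables for the gates turn the circuit into a formula. The resulting quantified Boolean formula has length $L(\log N)^{O(1)}$ and can be written within a time bound of the same form in either machine model. Evaluating it gives the claim.
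\end{proof}

\section{Conclusion}

For every $k\ge2$, deciding the existential $k$-pebble game or the strong $k$-consistency test takes deterministic time $N^{2k-2}/(\log N)^{O(1)}$ or more. The optimal exponent on RAMs is therefore $2k-O(1)$. It equals $2k-2$ for arc consistency and, for all $k$, for the local game.

For the unrestricted game with $k\ge3$ we have only located the exponent in the interval $[2k-2,2k]$. By Theorem~\ref{thm:tight}, the remaining factor comes from Spoiler's non-local moves, and showing that any polynomial part of it is necessary requires a new lower bound for quantified Boolean formulas. It may be easier to look for a faster algorithm, starting with path consistency, where the exponent lies between $4$ and $6$. Our diagonalization does not cover randomized algorithms.

\end{document}
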